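# Hunt's hypothesis for Lévy processes fails only through a hidden uniform motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Getoor conjectured that Lévy processes satisfy Hunt's hypothesis (H), apart from exceptions like uniform motion. Sun recently showed that driftless subordinators can be exceptions. We characterise all the exceptions: a Lévy process in $\mathbb R^d$ fails (H) if and only if some Borel function of it moves at unit speed on a set where the process spends positive time. We deduce a test in terms of the Lévy triplet whose two halves differ by a logarithmic factor, and a comparison theorem. We also answer a question of Hu and Sun by constructing a real Lévy process of unbounded variation, with smooth densities, that fails (H).

## 1. Introduction

Let $X$ be a Lévy process in $\mathbb R^d$ with $X_0=0$, Lévy measure $\Pi$ and $Ee^{iu\cdot X_t}=e^{-t\psi(u)}$. Write $P^x$ for the law of $x+X$, $P_t$ for the semigroup, $R_\lambda$ for the resolvent and $m$ for Lebesgue measure. For a path $w$, put $\tau_B=\inf\{t>0:w_t\in B\}$.

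A nearly Borel set $B$ is *thin* if $P^x(\tau_B=0)=0$ for all $x$. It is *polar* if $P^x(\tau_B<\infty)=0$ for all $x$, and *essentially polar* if this holds for $m$-a.e. $x$. Subsets of countable unions of thin sets are *semipolar*.

Hypothesis (H) says that every semipolar set is contained in a polar set. Hypothesis $(\mathrm H_m)$ is the weaker statement with "essentially polar" in place of "polar". The two coincide when $X$ has resolvent densities [9, §2.2]. Deciding which Lévy processes satisfy (H) has been called the major open problem of their potential theory [1, p. 70]; see also [9, 16].

### Previous results

For processes with resolvent densities, the following is known.

* (H) holds if $|\operatorname{Im}\psi|\le C(1+\operatorname{Re}\psi)$ (Kanda [11] and Forst [7], in a form due to Rao). More generally, it holds if $|1+\psi|\le(1+\operatorname{Re}\psi)f(1+\operatorname{Re}\psi)$ for an increasing $f$ with $\int^\infty ds/(sf(s))=\infty$ (Rao [14]). Extensions are surveyed in [9].
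* (H) holds if and only if the $\lambda$-energy of every finite measure of finite energy tends to $0$ as $\lambda\to\infty$ [14, 10]. Kanda [12] gave a related criterion using capacities.

Sun [16] constructed a driftless subordinator with smooth densities that fails (H), and two-sided examples of bounded variation. In [17] he found such subordinators with Lévy density between any two powers. He also showed there that (H) is not preserved by independent sums.

These results do not describe the class of exceptions, which Getoor left unspecified. To my knowledge they also leave open Question 6 of Hu and Sun [9]: does every real Lévy process with $\int(1\wedge|x|)\Pi(dx)=\infty$ satisfy (H)?

### New results

Call a Borel function $T:\mathbb R^d\to\mathbb R$ a *clock on the Borel set $G$* if, for every $x\in G$,
$$\lim_{t\downarrow0}\frac{T(x+X_t)-T(x)}t=1\quad\text{almost surely.}$$

**Theorem 1.** *Let $X$ be any Lévy process in $\mathbb R^d$.*

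1. *$X$ fails (H) if and only if it has a clock on a set $G$ with $E\int_0^\infty 1_G(X_t)\,dt>0$.*
2. *$X$ fails $(\mathrm H_m)$ if and only if it has a clock on a set $G$ with $m(G)>0$.*

So Getoor's conjecture becomes true once uniform motion is understood infinitesimally and in a measurable coordinate.

Clocks can be detected from the triplet. Let $W^u$ be the real Lévy process obtained from $u\cdot X$ by reducing every jump modulo $2\pi$ to $(-\pi,\pi]$. Let $\sigma_u^2$ be its Gaussian coefficient and $\Pi_u$ its Lévy measure. Its truncated mean and variance are
$$\nu_u(h)=EW_1^u-\int_{|y|>h}y\,\Pi_u(dy),\qquad V_u(h)=\sigma_u^2+\int_{|y|\le h}y^2\,\Pi_u(dy).$$
Put
$$\delta(t)=\inf_{u\in\mathbb R^d,\ h>0}\Big\{|t\nu_u(h)-1|+\sqrt{tV_u(h)}+t\int_{|y|>h}|y|\,\Pi_u(dy)\Big\},\qquad\delta_n=\delta(2^{-n}).\tag{1}$$

**Theorem 2.**

1. *If $\sum_n\delta_n<\infty$, then $X$ fails $(\mathrm H_m)$, and hence fails (H).*
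2. *If $\sum_{n\ge2}\delta_n/(\log n)^2=\infty$, then $X$ satisfies $(\mathrm H_m)$.*

**Theorem 3.** *Let $Y$ be a Lévy process whose exponent satisfies $|\psi_Y-\psi|\le C(1+\operatorname{Re}\psi)$. If $Y$ satisfies $(\mathrm H_m)$, so does $X$.*

In particular, adding any independent symmetric Lévy process preserves $(\mathrm H_m)$. Theorem 3 removes from the sum theorem of Hu and Sun [8, Theorem 4.1] the hypothesis that measures of finite energy for the sum have finite energy for the first summand.

**Theorem 4.** *Let $d=1$.*

1. *For every $\alpha\in(0,1)$ there is a Lévy process that fails (H) and has $\int(1\wedge|x|)\Pi(dx)=\infty$ and $\operatorname{Re}\psi(u)\ge c|u|^\alpha$. In particular, it has smooth transition densities.*
2. *For $\theta>0$ put $q_k=\lceil k^\theta\rceil+3$. Consider the driftless subordinator with jumps of size $x_k=2\pi/(q_1\cdots q_k)$ at rate $\lambda_k=2^{k-1}(q_k-2)/(2\pi)$, $k\ge1$. It has smooth transition densities. It satisfies (H) if $\theta<2$ and fails (H) if $\theta>2$. Rao's condition fails for every $\theta>1$.*
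3. *Suppose that, near the origin, $\Pi$ has a density that is nonincreasing in $|x|$ on each side. Then $X$ fails (H) if and only if it has bounded variation and nonzero drift.*

Part 1 answers Question 6 of [9] in the negative. Part 3 covers all self-decomposable processes on the line.

Theorem 1 is exact, but the explicit test in Theorem 2 has a gap, which I have not closed. For instance, it does not decide the case $\theta=2$.

### Method and credit

Maller [13], extending Doney [3], characterised when a real Lévy process is positive with probability tending to one along a sequence of small times. His method is to choose a truncation level for each time and compare the truncated mean with the small-jump variance and the large jumps. This decides whether the process looks like a drift at that scale.

Formula (1) applies that comparison to every winding $W^u$ of the process, and we splice the drifts found at different scales into one clock. The converse needs the separate argument of Sections 2 and 3.

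Examples in which the position determines the time appear in Fitzsimmons [6] and Sun [17, §1.1]. The examples in Theorem 4 use nested lattices with telescoping drifts, as in [16].

### Standard tools

We use the following facts from [2, I.10, II.2, II.3].

* Excessive functions are nearly Borel and almost surely right-continuous along paths.
* A nearly Borel set that is hit with positive probability, from a given initial law, has a compact subset with the same property.
* A Borel set $B$ with $P^x(\tau_B=0)=0$ for all $x\in B$ is semipolar.

We also use the martingale inequalities of Doob and Davis, and the following two results.

* *Maximal ergodic theorem* [4, VIII.7]. If $S_t$ is a measurable semigroup of contractions of both $L^1$ and $L^\infty$, then $\|\sup_t|t^{-1}\int_0^tS_sF\,ds|\|_2\le C\|F\|_2$. The same bound follows for Abel means, which are averages of these means.
* *Efron–Stein inequality* [5]. The variance of a function of independent variables is at most the sum, over the variables, of its expected conditional variance given all the other variables.

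Projections of Borel sets are universally measurable, and all measures are completed. The constants $c,C>0$ may change from line to line.

## 2. The hitting time of a thin set can be predicted

In Sections 2 and 3, $\mu$ is either $m$ or $R_1(0,\cdot)$, and $Q=\int P^x\mu(dx)$. In both cases $\mu P_t\le e^t\mu$.

Say that $X$ *fails* $(\mathrm H_\mu)$ if some thin set is hit with positive $Q$-measure. For $\mu=R_1(0,\cdot)$, a set is hit with positive $Q$-measure exactly when it is hit from $0$ with positive probability. By translation invariance, failure of $(\mathrm H_\mu)$ is then the same as failure of (H). So Theorem 1 asserts that $X$ fails $(\mathrm H_\mu)$ if and only if it has a clock on a set of positive $\mu$-measure.

Let $p(s)=3e^{-s}(1-e^{-s})^21_{\{s>0\}}$. This is a probability density with $\int_0^3p=(1-e^{-3})^3>5/6$. Given functions $a_k$ on $\mathbb R^d$, put
$$D_k(w,t)=2^k\int_{|s-t|\le15\cdot2^{-k}}\big|a_k(w_s)-p(2^k(t-s))\big|\,ds,\qquad t\ge15\cdot2^{-k}.$$

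**Proposition 5.** *Suppose $X$ fails $(\mathrm H_\mu)$, and let $Y$ be an independent copy of $X$. There are a thin compact set $K$ with $Q(\tau_K<\infty)>0$, bounded Borel functions $a_k\in L^1(\mu)$, and numbers $e_k\ge0$ with $\sum e_k<\infty$, such that for $0<r\le1$:*

* **(P1)** *$D_k(w,\tau_K)\to0$ for $Q$-a.e. $w$ with $\tau_K<\infty$;*
* **(P2)** $\int E|a_k(x+Y_r)-a_k(x+X_r)|^2\,\mu(dx)\le re_k$;
* **(P3)** $\int E\sup_{s\le r}|a_k(x+Y_s)-a_k(x+X_s)|^2\,\mu(dx)\le r(1+4^kr^2)e_k$.

*Proof.* **Step 1: potentials.** Let $B$ be thin and hit with positive $Q$-measure. The same is true of $B\cap\{x:E^xe^{-\tau_B}\le\eta\}$ for some $\eta<1$, and then of a compact subset $K$ of this set.

Let $N_t(w)=\#\{0<s\le t:w_s\in K\}$. By the strong Markov property, the time $\tau_j$ of the $j$th visit satisfies $E^xe^{-\tau_j}\le\eta^{j-1}E^xe^{-\tau_K}$. Also $E^xe^{-\tau_K}\le CR_11_{K'}(x)$, where $K'$ is the unit neighbourhood of $K$. Hence $x\mapsto E^xN_t^2$ and the $\lambda$-excessive functions
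$$g_\lambda(x)=E^x\int_0^\infty e^{-\lambda t}\,dN_t,\qquad\lambda\ge1,$$
are bounded and $\mu$-integrable. Since the visits are countable, $R_\lambda1_K\equiv0$.

The Markov property gives
$$g_\alpha-g_\beta=(\beta-\alpha)R_\beta g_\alpha\qquad(\alpha,\beta\ge1).\tag{2}$$
It also shows that the additive functional
$$M^\lambda_t=g_\lambda(w_t)-g_\lambda(w_0)-\lambda\int_0^tg_\lambda(w_s)\,ds+N_t$$
is a right-continuous square-integrable martingale under every $P^x$.

Write $\|\cdot\|$ for the norm of the real space $L^2(Q)$. Then
$$\|M_t^1\|^2\le Ct\qquad(t\le1).\tag{3}$$
For $\mu=m$, the left side is finite and linear in $t$. For $\mu=R_1(0,\cdot)$, put $v(s)=E^0(M^1_s)^2=O(1+s)$. The left side is then
$$\int_0^\infty e^{-s}\big(v(s+t)-v(s)\big)\,ds\le(e^t-1)\int_0^\infty e^{-s}v(s)\,ds.$$

**Step 2: translating whole paths.** For a function $F$ on path space, put
$$\mathbf P_tF(w)=\int F(w+y)\,P(X_t\in dy),\qquad\mathbf R_\lambda=\int_0^\infty e^{-\lambda t}\mathbf P_t\,dt.$$
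Since $\mu P_t\le e^t\mu$, the operators $e^{-t}\mathbf P_t$ contract every $L^q(Q)$, $1\le q\le\infty$. They form a strongly continuous semigroup on $L^2(Q)$, as one checks on functions $f(w_0)F(w-w_0)$ with $f\in C_c$.

Consequently $(\lambda-1)\mathbf R_\lambda\to I$ strongly. Moreover $\langle\mathbf R_\lambda F,F\rangle\ge0$ for $\lambda\ge1$, because $F=\lim_{t\downarrow0}t^{-1}(I-e^{-\lambda t}\mathbf P_t)\mathbf R_\lambda F$.

We claim that, almost surely under every $P^x$,
$$\mathbf R_\lambda N_t=\int_0^tg_\lambda(w_s)\,ds.\tag{4}$$
The left side is an increasing additive functional with finite mean. It is continuous, since its jump at time $t$ is $R_\lambda1_K(w_t)=0$. Both sides have the bounded $\lambda$-potential $R_\lambda g_\lambda$. The integral of $e^{-\lambda s}$ against their difference is therefore a continuous martingale of finite variation, so it vanishes. This proves (4).

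Apply $(\beta-\alpha)\mathbf R_\beta$ to the definition of $M^\alpha_t$. By (2) and (4), the result is
$$(g_\alpha-g_\beta)(w_t)-(g_\alpha-g_\beta)(w_0)-\int_0^t(\alpha g_\alpha-\beta g_\beta)(w_s)\,ds.$$
This equals $M_t^\alpha-M_t^\beta$. Interchanging $\alpha$ and $\beta$ as well, we get
$$M_t^\alpha-M_t^\beta=(\beta-\alpha)\mathbf R_\beta M_t^\alpha=(\beta-\alpha)\mathbf R_\alpha M_t^\beta.\tag{5}$$

The first equality, with $\alpha=1$, gives $\|M_t^\beta\|\to0$ as $\beta\to\infty$. The second gives $\langle M_t^\alpha-M_t^\beta,M_t^\beta\rangle\ge0$ for $\beta\ge\alpha$. Equivalently,
$$\|M_t^\alpha-M_t^\beta\|^2\le\|M_t^\alpha\|^2-\|M_t^\beta\|^2\qquad(\beta\ge\alpha\ge1).\tag{6}$$

**Step 3: proof of (P1).** In this step $\alpha,\beta,\lambda$ are integers. Fix $t_0$ and put $S^\lambda=\sup_{t\le t_0}|M_t^\lambda|$. By (5), $S^\beta\le S^\alpha+(\beta-1)\mathbf R_\beta S^\alpha$ for $\beta>\alpha$. The maximal ergodic theorem and Doob's inequality give
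$$\Big\|\sup_{\beta\ge\alpha}S^\beta\Big\|\le C\|M^\alpha_{t_0}\|\longrightarrow0.$$
So, $Q$-a.e., $M^\lambda\to0$ uniformly on compact time intervals.

Fix such a path with $0<\tau:=\tau_K<\infty$. Choose $\varepsilon>0$ so that $\tau$ is the only visit to $K$ in $(0,t_0]$, where $t_0=\tau+2\varepsilon$. On $[0,t_0]$, the function
$$z(s)=g_\lambda(w_s)-e^{-\lambda(\tau-s)}1_{\{s<\tau\}}$$
satisfies $dz=\lambda z\,ds+dM^\lambda$. Solving backwards from $t_0$ gives
$$|z(s)|\le3S^\lambda+e^{-\lambda\varepsilon}\|g_1\|_\infty\qquad(0\le s\le\tau+\varepsilon).$$

With $\lambda=2^k$, define
$$a_k=3(g_\lambda-2g_{2\lambda}+g_{3\lambda}),\qquad b_k=3(g_\lambda-4g_{2\lambda}+3g_{3\lambda}).$$
Then $a_k(w_s)-p(2^k(\tau-s))\to0$ uniformly on $[0,\tau+\varepsilon]$. This proves (P1).

**Step 4: proof of (P2) and (P3).** For a finite combination $f=\sum c_ig_{\lambda_i}$, put
$$M^f=\sum c_iM^{\lambda_i},\qquad\mathcal E(f)=\liminf_{t\downarrow0}t^{-1}\|M^f_t\|^2.$$
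Both $a_k$ and $b_k$ are fixed linear combinations of $g_\lambda-g_{2\lambda}$ and $g_{2\lambda}-g_{3\lambda}$. So (6) telescopes over $k$. By (3) and Fatou's lemma,
$$\sum_k\big(\mathcal E(a_k)+\mathcal E(b_k)\big)<\infty.\tag{7}$$

Orthogonality of martingale increments gives $\|M^f_t\|^2\le e^t\lceil t/s\rceil\|M_s^f\|^2$ for every $s>0$. Hence $\|M_t^f\|^2\le te^t\mathcal E(f)$.

Write $X_r$ as a sum of $n$ independent increments. The Efron–Stein inequality gives
$$\int\operatorname{Var}f(x+X_r)\,\mu(dx)\le ne^r\|f(w_{r/n})-f(w_0)\|^2\le ne^r\big(\|M^f_{r/n}\|+O(1/n)\big)^2.$$
Letting $n\to\infty$, we obtain
$$\int E|f(x+Y_r)-f(x+X_r)|^2\,\mu(dx)\le2re^r\mathcal E(f).\tag{8}$$

Take $e_k=C(\mathcal E(a_k)+\mathcal E(b_k))$. Then (P2) is (8) for $f=a_k$. For (P3), write the identity
$$a_k(w_s)=a_k(w_0)+M_s^{a_k}+2^k\int_0^sb_k(w_v)\,dv$$
for $w=x+Y$ and $w=x+X$, and subtract. By Doob's inequality, the martingales contribute at most $Cr\mathcal E(a_k)$. By Cauchy–Schwarz and (8), the integral contributes at most $C4^kr^3\mathcal E(b_k)$.

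Finally, $a_k$ is nearly Borel. We replace it by a bounded Borel function that agrees with it at all times along $Q$-a.e. path. ∎

## 3. Proof of Theorem 1

### A clock gives a nonpolar semipolar set

Let $T$ be a clock on $G$, with $\mu(G)>0$, and put $B_a=G\cap\{T=a\}$. Then $P^x(\tau_{B_a}=0)=0$ for $x\in B_a$. So every $B_a$ is semipolar.

For both choices of $\mu$ we have $\int_0^\infty\mu P_t(G)\,dt>0$. By the Markov property and Fubini's theorem, the following holds for a set of paths $w$ of positive $Q$-measure: the function $f=T\circ w$ has right derivative $1$ on a subset of $\{t>0:w_t\in G\}$ of positive Lebesgue measure.

For some $\varepsilon>0$, this subset has a part $I$ of positive outer measure and diameter less than $\varepsilon$ such that $f(t+s)-f(t)\ge s/2$ for $t\in I$ and $0<s<\varepsilon$. The inverse of $f|_I$ is Lipschitz, so $f(I)$ has positive outer measure.

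The analytic set $\{(w,a):\tau_{B_a}(w)<\infty\}$ therefore has positive $Q(dw)\,da$-measure. Hence some $B_a$ is hit with positive $Q$-measure, and $X$ fails $(\mathrm H_\mu)$.

### Construction of a clock

Suppose $X$ fails $(\mathrm H_\mu)$. We construct a clock for $Y$, which has the same law as $X$.

By (P1), there are an integer $k_0\ge0$ and a rational $t_*\ge30\ell$, where $\ell=2^{-k_0}$, such that
$$\mathcal G=\big\{w:\ |\tau_K-t_*|\le\ell/4,\ \ D_k(w,\tau_K)\le1/12\text{ for all }k\ge k_0\big\}$$
has positive $Q$-measure.

For an arbitrary path $w$, which need not hit $K$, define times $t_k$ as follows. Put $t_{k_0-1}=t_*$. For $k\ge k_0$, let $t_k$ be the smallest maximiser of the continuous function
$$\Gamma_k(t)=2^k\int_{t-3\cdot2^{-k}}^ta_k(w_s)\,ds\qquad\text{on }\{t:|t-t_{k-1}|\le6\cdot2^{-k}\}.$$
Then $\Theta(w)=\lim t_k$ exists and is a Borel function of $w$, and $|\Theta-t_k|\le6\cdot2^{-k}$.

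For $y\in\mathbb R^d$ and $0\le r\le\ell$, put
$$\Delta_k(w,y,r)=\Big(30\cdot2^k\int_0^{2t_*}|a_k(w_s+y)-a_k(w_{s+r})|^2\,ds\Big)^{1/2}.$$
By Cauchy–Schwarz, for $k\ge k_0$ and $|t-t_*|\le2\ell$,
$$|D_k(w+y,t-r)-D_k(w,t)|\le\Delta_k(w,y,r).\tag{9}$$

**Lemma 6.** *Let $n\ge k_0$, $|t-t_*|\le\ell$ and $0\le r\le\ell$. Suppose $D_k(w,t)\le1/6$ and $\Delta_k(w,y,r)\le1/6$ for $k_0\le k\le n$. Then*
$$|\Theta(w+y)-\Theta(w)+r|\le18\cdot2^{-n}.$$

*Proof.* Suppose $|t_{k-1}-t|\le6\cdot2^{-k}$ and $D_k(w,t)\le1/3$. For $t'$ in the search interval, $\Gamma_k(t')$ is within $1/3$ of $\int_v^{v+3}p$, where $v=2^k(t-t')$. This integral exceeds $5/6$ at $v=0$ and is below $1/6$ for $|v|\ge3$. Hence $|t_k-t|\le3\cdot2^{-k}$.

By induction, $|\Theta(w)-t|\le9\cdot2^{-n}$. By (9), the same argument applies to the pair $(w+y,t-r)$. ∎

The Markov property at time $s$ and (P3) give
$$\int\sup_{r\le2^{-n}}\Delta_k(w,Y_r,r)^2\,d(Q\otimes P)\le C2^{k-n}(1+4^{k-n})e_k.$$
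For fixed $j\ge1$, the right side is summable over all pairs $(n,k)$ with $n\ge k_0$ and $k_0\le k\le n+j$.

By the Borel–Cantelli lemma and Lemma 6, for almost every $(w,Y)$ with $w\in\mathcal G$, every $j$ and all large $n$,
$$|\Theta(w+Y_r)-\Theta(w)+r|\le18\cdot2^{-n-j}\le36\cdot2^{-j}r\qquad(2^{-n-1}<r\le2^{-n}).$$
Thus $\Theta(w+Y_r)-\Theta(w)=-r+o(r)$.

Now $Q$ is the image of $\mu\otimes P^0$ under $(x,w^0)\mapsto x+w^0$. By Fubini's theorem, we can fix one path $w^0$ such that
$$T(x)=-\Theta(x+w^0)$$
is a clock for $Y$ on a Borel set of positive $\mu$-measure. This proves Theorem 1. ∎

**Remark 7.** The construction used only (P1) and (P3). It gives a clock for any Lévy process $Y$, independent of $X$, for which these two properties hold with bounded Borel $a_k$ and summable $e_k$.

## 4. Proof of Theorem 2

### Part 1

Choose $u_n$ and a truncation level that attain the infimum in (1), at $t=2^{-n}$, to within $2^{-n}$. Put $Z_n(s)=W^{u_n}_s-2^ns$. Split $W^{u_n}$ at that level into its truncated mean, its small-jump martingale (including the Gaussian part) and its large jumps. Doob's inequality gives
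$$E\sup_{s\le2^{-n}}|Z_n(s)|\le2(\delta_n+2^{-n}).$$
Since $Z_n$ has stationary increments,
$$\sum_nE\sup_{s\le2^{j-n}}|Z_n(s)|<\infty\qquad\text{for every }j.\tag{10}$$

Take independent uniform phases $\alpha_n\in[0,2\pi)$, independent of $X$. Let $\phi_n(x)\in[0,2\pi)$ be $(u_{n+1}-2u_n)\cdot x+\alpha_n$ modulo $2\pi$. Define
$$T(x)=u_0\cdot x+\sum_{n\ge0}2^{-n-1}\phi_n(x).$$

Fix $x$ and $j$. The identity
$$\phi_n(x+X_s)-\phi_n(x)=Z_{n+1}(s)-2Z_n(s)\tag{11}$$
always holds modulo $2\pi$. It holds exactly whenever the right side is smaller in modulus than the distance from $\phi_n(x)$ to $\{0,2\pi\}$.

The variable $\phi_n(x)$ is uniform and independent of $X$. So (10) and the Borel–Cantelli lemma show that, almost surely, for all large $n$, both (11) and $|Z_n(s)|\le1$ hold for all $s\le2^{j-n}$. For each of the finitely many remaining $n$, (11) holds for small $s$ by right continuity. Also $u_0\cdot X_s=s+Z_0(s)$ for small $s$.

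For small $s$, choose $k$ with $2^{j-k-1}<s\le2^{j-k}$. The terms with $n<k$ telescope to $2^{-k}Z_k(s)-Z_0(s)$. Therefore
$$|T(x+X_s)-T(x)-s|\le2^{-k}|Z_k(s)|+2\pi2^{-k}\le16\cdot2^{-j}s.$$
Here $j$ is arbitrary. By Fubini's theorem, we can fix the phases so that $T$ is a clock on a set of full Lebesgue measure. Theorem 1 completes the proof. ∎

### Part 2

We first show that the estimate by truncation can be reversed.

**Lemma 8.** *There is an absolute constant $C$ such that, for all $u$ and $t>0$,*
$$\delta(t)\le\frac Ct\int_0^tE\big|e^{i(u\cdot X_s-s/t)}-1\big|\,ds.$$

*Proof.* Let $\varepsilon>0$ be an upper bound for the average on the right. Taking the zero frequency in (1) shows that $\delta\le1$, so we may assume $\varepsilon\le1/24$. Put $Z_s=W^u_s-s/t$, $\xi=e^{iZ}$ and $Z^*=\sup_{s\le t/2}|Z_s|$.

For $0<a\le1$, let $S=\inf\{s:|Z_s|>a\}$. If $S$ is finite, then $a\le|Z_S|\le1+\pi$, so $|\xi_S-1|\ge2a/3$. For each $v$, one of $|\xi_{S+v}-1|$ and $|\xi_{S+v}/\xi_S-1|$ is then at least $a/3$. Integrating over $v\in(0,t/2)$ and using the strong Markov property gives
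$$\frac t2P(Z^*>a)\le2\int_0^tP(|\xi_s-1|\ge a/3)\,ds.$$

Hence $E(Z^*\wedge1)\le12\varepsilon$. The strong Markov property also gives
$$P(Z^*>j(1+\pi))\le P(Z^*>1)^j\le(12\varepsilon)^j.$$
So $EZ^*\le C\varepsilon$, and therefore $E\sup_{s\le t}|Z_s|\le C\varepsilon$. It follows that $|EZ_t|\le C\varepsilon$. By Davis's inequality, the quadratic variation satisfies $E([W^u]_t^{1/2})\le C_1\varepsilon$.

Take $h=2C_1\varepsilon$. Then $P([W^u]_t\le h^2)\ge1/2$. Since $1-e^{-x}\ge(x\wedge1)/2$,
$$\frac1{2e}\le Ee^{-[W^u]_t/h^2}\le\exp\Big(-\frac t2\big(h^{-2}V_u(h)+\Pi_u(|y|>h)\big)\Big).$$
So $tV_u(h)\le4h^2$ and $t\Pi_u(|y|>h)\le4$.

Restricting to the event that exactly one jump exceeds $h$ in modulus by time $t$ gives
$$e^{-4}\,t\int_{|y|>h}|y|\,\Pi_u(dy)\le E([W^u]_t^{1/2})\le C_1\varepsilon.$$
Finally, $t\nu_u(h)-1=EZ_t-t\int_{|y|>h}y\,\Pi_u(dy)$. All three terms in (1) are thus at most $C\varepsilon$. ∎

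Now suppose $X$ fails $(\mathrm H_m)$. We show that $\sum\delta_n/(\log n)^2<\infty$. Use the objects of Section 3 with $\mu=m$, so that $Q$ is invariant under $w\mapsto w+y$. By (P2),
$$\int\Delta_k(w,Y_r,r)^2\,d(Q\otimes P)\le C2^kre_k.\tag{12}$$

**Step 1: cutoffs.** For $j\ge k_0$, put
$$\chi_j(w)=\sup_{|t-t_*|\le\ell}\Big(1-\frac{|t-t_*|}\ell-6\max_{k_0\le k\le j}D_k(w,t)\Big)_+.$$
These functions take values in $[0,1]$, decrease in $j$, and are at least $1/4$ on $\mathcal G$.

If $\chi_{k_0}(w)>0$, then $\int_0^{2t_*}|a_{k_0}(w_s)|\,ds\ge2\ell/3$. Since $a_{k_0}\in L^1(m)$, we get $Q(\chi_{k_0}>0)<\infty$. The numbers
$$c_k=e_k+\int(\chi_{k-1}-\chi_k)\,dQ,\qquad k>k_0,$$
are therefore summable. By (9), for $0\le r\le\ell$,
$$|\chi_j(w+y)-\chi_j(w)|\le r/\ell+6\max_{k_0\le k\le j}\Delta_k(w,y,r).\tag{13}$$

For large $n$, put
$$J=\lceil4\log_2n\rceil,\qquad\beta_n=n^{-2}+\sum_{|k-n|\le J}c_k.$$
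Each $c_k$ occurs for $O(\log k)$ values of $n$, all with $\log n\asymp\log k$. Hence
$$\sum_n\beta_n/\log n<\infty.\tag{14}$$

**Step 2: an approximate eigenfunction.** Put $F=\chi_{n+J}\,e^{-i2^n\Theta}$. We claim that, for $0<r\le2^{-n}$,
$$\int\big|F(w+Y_r)-e^{i2^nr}F(w)\big|\,d(Q\otimes P)\le C\beta_n.\tag{15}$$
With $\zeta=\Theta(w+Y_r)-\Theta(w)+r$, the integrand is at most
$$|\chi_{n+J}(w+Y_r)-\chi_{n+J}(w)|+\chi_{n+J}(w)\min(2,2^n|\zeta|).$$

In the first term, replacing $\chi_{n+J}$ by $\chi_{n-J}$ changes the integral by at most $2\beta_n$. After this replacement, (12) and (13) bound the $L^2$ norm of the term by $C2^{-J/2}$. The term vanishes outside a set of measure $2Q(\chi_{k_0}>0)$. So its integral is at most $C2^{-J/2}\le Cn^{-2}$.

For the second term, let $\kappa$ be the first $k\ge k_0$ with $\Delta_k(w,Y_r,r)>1/6$, and let $\kappa=\infty$ if there is none. By (12), the set $\{\kappa=k\}$ has measure at most $C2^{k-n}e_k$. If $\chi_{n+J}(w)>0$ and $\kappa>n$, Lemma 6 gives $|\zeta|\le36\cdot2^{-\min(\kappa,\,n+J+1)}$. The integral of the second term is therefore at most
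$$C\Big(\sum_{k\le n}2^{k-n}e_k+\sum_{n<k\le n+J}e_k+2^{-J}\Big)\le C\beta_n.$$
This proves (15).

**Step 3: extracting a frequency.** From now on, $\hat f(u)=(2\pi)^{-d/2}\int e^{-iu\cdot x}f(x)\,dx$. Put $F_w(x)=F(x+w)$ and $\rho(du)=E^0|\widehat{F_w}(u)|^2\,du$. The mass of $\rho$ is $\int\chi_{n+J}^2\,dQ$, which lies between two positive constants independent of $n$.

Let $y\in\mathbb R^d$, $\alpha\in\mathbb R$, and let $L\ge1$ be an integer. Plancherel's theorem, the bound $|F|\le1$ and a telescoping sum give
$$\int|e^{iL(u\cdot y-\alpha)}-1|^2\rho(du)=\int|F(w+Ly)-e^{iL\alpha}F(w)|^2\,dQ\le2L\int|F(w+y)-e^{i\alpha}F(w)|\,dQ.$$

For $|z|=1$ we have
$$|z-1|\le\pi2^{-J}+2\sum_{j=0}^J2^{-j}|z^{2^j}-1|^2.$$
Indeed, write $z=e^{i\vartheta}$ with $0<|\vartheta|\le\pi$, and choose $j\ge0$ with $\pi/2<2^j|\vartheta|\le\pi$. Then $|z-1|\le\pi2^{-j}$ and $|z^{2^j}-1|^2\ge2$.

Combine the last two displays, take $y=Y_r$ and $\alpha=2^nr$, and use (15). This gives
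$$\int\Big(2^n\int_0^{2^{-n}}E\big|e^{i(u\cdot X_r-2^nr)}-1\big|\,dr\Big)\rho(du)\le CJ\beta_n.$$
Lemma 8 now yields $\delta_n\le C\beta_n\log n$, and (14) finishes the proof. ∎

## 5. Proof of Theorem 3

Suppose $X$ fails $(\mathrm H_m)$. We show that $Y$ does too. Take $Y$ independent of $X$, and use the functions of Section 2 with $\mu=m$.

By (2),
$$\hat g_\lambda=\frac{1+\psi}{\lambda+\psi}\,\hat g_1,\qquad\|g_\lambda\|_2^2\le\|g_1\|_\infty\|g_\lambda\|_1=\frac C\lambda.\tag{16}$$
In particular, $2^k\hat b_k=-\psi\hat a_k$.

By Plancherel's theorem, (8) reads $\int(1-e^{-2r\operatorname{Re}\psi})|\hat f|^2\le re^r\mathcal E(f)$. Letting $r\downarrow0$ gives $2\int\operatorname{Re}\psi\,|\hat f|^2\le\mathcal E(f)$. Together with (7) and (16), this shows that the numbers
$$e_k'=\int(1+\operatorname{Re}\psi)(1+4^{-k}|\psi|^2)\,|\hat a_k|^2\,du\tag{17}$$
are summable.

Convolve $a_k$ with a smooth compactly supported probability density to get $\tilde a_k$ with $\|\tilde a_k-a_k\|_1\le4^{-k}$. Then $\sum_k2^k\int_0^t|\tilde a_k-a_k|(w_s)\,ds<\infty$ holds $Q$-a.e. for every $t$. So (P1) holds for $\tilde a_k$.

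It remains to check (P3). Write $a=\tilde a_k$, and note that $|\hat a|\le|\hat a_k|$. Let $L_X$ and $L_Y$ be the generators. By Dynkin's formula, $a(x+Y_s)-a(x+X_s)$ is the sum of a difference of two martingales and the two terms
$$\int_0^s(L_Y-L_X)a(x+Y_v)\,dv,\qquad\int_0^s\big(L_Xa(x+Y_v)-L_Xa(x+X_v)\big)\,dv.$$
We bound $\int E\sup_{s\le r}|\cdot|^2\,dx$ for each part.

* The martingales contribute at most $Cr\int(\operatorname{Re}\psi+\operatorname{Re}\psi_Y)|\hat a|^2\le Cre'_k$.
* The first integral contributes at most $r^2\int|\psi_Y-\psi|^2|\hat a|^2\le Cr^22^ke_k'$. Here we used $1+\operatorname{Re}\psi\le2^{k+1}(1+4^{-k}|\psi|^2)$.
* For the second integral, note that
$$E|e^{iu\cdot Y_v}-e^{iu\cdot X_v}|^2=2\operatorname{Re}\big(1-e^{-v(\psi_Y+\bar\psi)}\big)\le2v|\psi_Y+\bar\psi|\le Cv(1+\operatorname{Re}\psi).$$
So it contributes at most $Cr^3\int(1+\operatorname{Re}\psi)|\psi|^2|\hat a|^2\le Cr^34^ke'_k$.

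Thus (P3) holds with $Ce_k'$ in place of $e_k$. By Remark 7, $Y$ has a clock on a set of positive Lebesgue measure. By Theorem 1, it fails $(\mathrm H_m)$. ∎

## 6. Proof of Theorem 4

### Part 1: unbounded variation

For $j\ge0$ put $n_j=4^j$, $d_j=2^{-3^j}$ and $x_j=2\pi d_j2^{-n_j}$. Define
$$X=S+\sum_{j\ge1}x_j(N_j^+-N_j^-),$$
with all components independent. Here $S$ is symmetric stable with Lévy density $|x|^{-1-\alpha}$. The Poisson processes $N_j^+$ and $N_j^-$ have rates $(1+d_{j-1}-d_j)/x_j$ and $1/x_j$.

Per unit time, the $j$th term has mean $d_{j-1}-d_j$ and variance at most $3x_j$. So the series converges in $L^2$ to a Lévy process. Each term contributes at least $2$ to $\int(1\wedge|x|)\Pi(dx)$, and $S$ ensures that $\operatorname{Re}\psi(u)\ge c|u|^\alpha$.

For $n_j\le n<n_{j+1}$, take $u=2^n/d_j$, so that $u=2^{n+o(n)}$. Then $ux_i\in2\pi\mathbb Z$ for $i\le j$, and $0<ux_i<\pi$ for $i>j$.

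The contribution of the series to $W_s^u$ therefore has mean $sud_j=2^ns$. For $s\le2^{-n}$, its variance is at most
$$6\cdot2^{-n}u^2x_{j+1}=12\pi\,2^{n-n_{j+1}}d_j,$$
since $d_{j+1}=d_j^3$. The contribution of $S$ has expected modulus at most $s\int(|ux|\wedge\pi)|x|^{-1-\alpha}dx=Csu^\alpha$.

By Lemma 8,
$$\delta_n\le C\big(2^{n-n_{j+1}}d_j\big)^{1/2}+2^{-(1-\alpha)n+o(n)}.$$
This is summable in $n$, so $X$ fails (H) by Theorem 2. ∎

### Part 2: the threshold $\theta=2$

Put $u_k=q_1\cdots q_k$ and $u_0=1$. Then $\lambda_kx_k=2^{k-1}/u_{k-1}-2^k/u_k$, so
$$\sum_{k>n}\lambda_kx_k=2^n/u_n.\tag{18}$$

If $u_{k-1}<2|u|\le u_k$, then $\operatorname{Re}\psi(u)\ge c\lambda_k/q_k^2\ge c2^k/q_k$, while $\log|u|=O(k\log k)$. Hence $\operatorname{Re}\psi(u)/\log|u|\to\infty$. So the transition densities are smooth, and (H) is equivalent to $(\mathrm H_m)$.

We show that $\delta_n\asymp q_n^{-1/2}$. By Theorem 2, this gives the assertions about (H).

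For the upper bound, take $u=u_n$ and $h=\pi$. By (18), $\nu_u(h)=2^n$ and $V_u(h)\le2^n\cdot2\pi/q_{n+1}$.

For the lower bound, suppose that some $u,h$ give the braces in (1), at $t=2^{-n}$, a value $\varepsilon\le c_0q_n^{-1/2}$. Let $y_k\in(-\pi,\pi]$ be $ux_k$ modulo $2\pi$. Put $p_k=2^{-n}\lambda_k\asymp2^{k-n}q_k$.

For $k>n$, the last two terms of (1) give
$$|y_k|\le\varepsilon\max(p_k^{-1/2},p_k^{-1})\le C\varepsilon p_k^{-1/2}.$$
Therefore $q_k|y_k|\le Cc_0(2^{n-k}q_k/q_n)^{1/2}<\pi$, provided $c_0=c_0(\theta)$ is small. Since $y_{k-1}\equiv q_ky_k$ modulo $2\pi$, this forces $y_k=y_nu_n/u_k$ for all $k>n$. By (18),
$$\sum_{k>n}p_k|y_k|=\frac{|y_n|}{2\pi}\le\frac12.$$
Applying Cauchy–Schwarz to the terms with $k\le n$, we get
$$1-\varepsilon\le2^{-n}\nu_u(h)=\sum_{k:\,|y_k|\le h}p_ky_k\le\frac12+\varepsilon\Big(\sum_{k\le n}p_k\Big)^{1/2}\le\frac12+Cc_0.$$
This is impossible for small $c_0$.

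Finally, $|\psi(u_n)|\ge c2^n$ and $1+\operatorname{Re}\psi(u_n)\le C2^n/q_n$. An increasing $f$ satisfying Rao's inequality must therefore have $f(C2^n)\ge cq_n$. For $\theta>1$, this makes $\int^\infty ds/(sf(s))$ finite. ∎

### Part 3: monotone Lévy densities

If $X$ has bounded variation and drift $b\ne0$, then $X_t/t\to b$ almost surely [15, Theorem 43.20]. So $T(x)=x/b$ is a clock, and (H) fails.

A compound Poisson process satisfies (H), since it has no nonempty thin set. In all remaining cases, $X$ has a Gaussian part or $\Pi$ is infinite and absolutely continuous near $0$. Then $X_t$ has a density [15, Theorem 27.7]. It thus suffices to show that failure of $(\mathrm H_m)$ forces bounded variation and nonzero drift.

**Step 1: frequencies.** This step is a form of Rao's energy argument [14]. Suppose $(\mathrm H_m)$ fails, and put $\omega(du)=|(1+\psi)\hat g_1|^2du$. By (16), $\omega(|\psi|\le s)\le Cs$ for $s\ge1$. With $\lambda=2^k$, (16) also gives
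$$|\hat a_k|^2\,du\le36\lambda^4|\lambda+\psi|^{-6}\,\omega(du).$$
So, for $\lambda\ge L\ge1$, the integral of $|\hat a_k|^2$ outside $\{\lambda/L\le|\psi|\le L\lambda\}$ is at most $C/(L\lambda)$.

On $\mathcal G$ we have $\int_0^{2t_*}a_k(w_s)^2ds\ge c/\lambda$ for $k\ge k_0$, so $\|a_k\|_2^2\ge c/\lambda$. Fix $L$ large and use the summability of (17). For all large $k$ we obtain $u_k>0$ such that
$$|\psi(u_k)|\asymp2^k,\qquad\sum_k2^{-k}\big(1+\operatorname{Re}\psi(u_k)\big)<\infty.\tag{19}$$
In particular, $u_k\to\infty$.

**Step 2: truncated moments.** Let $(\gamma,\sigma^2,\Pi)$ be the triplet of $X$. Let $\overline\Pi^\pm$ be the two tails of $\Pi$, and let $\overline\Pi$ be their sum. As in [13], put
$$A(x)=\gamma+\overline\Pi^+(1)-\overline\Pi^-(1)-\int_x^1\big(\overline\Pi^+-\overline\Pi^-\big)(y)\,dy,\qquad U(x)=\sigma^2+\int(y^2\wedge x^2)\,\Pi(dy).$$
The function $\Phi(u)=u^2U(1/u)$ is nondecreasing and dominates $\overline\Pi(1/u)$. The Lévy–Khintchine formula gives $|\psi(u)+iuA(1/u)|\le C\Phi(u)$ for $u\ge1$.

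A nonincreasing density is a mixture of indicators of intervals $(0,b)$, and
$$\int_0^b(1-\cos ux)\,dx\ge c\int_0^b(u^2x^2\wedge1)\,dx.$$
Our hypothesis therefore gives $\Phi\le C(1+\operatorname{Re}\psi)$. By (19), the numbers $\varepsilon_k=2^{-k}\Phi(u_k)$ are summable, and $u_k|A(1/u_k)|\asymp2^k$ for large $k$.

Let $u\le v$ be the two numbers $u_k,u_{k+1}$ in increasing order. Then
$$|A(1/v)-A(1/u)|\le\int_{1/v}^{1/u}\overline\Pi(y)\,dy\le\frac{\Phi(v)}u\le C(\varepsilon_k+\varepsilon_{k+1})\,|A(1/u)|.$$
Hence $A(1/u_k)$ converges to a finite limit $b\ne0$, and $u_k\asymp2^k$.

Summability of $\varepsilon_k$ now gives $\int_1^\infty\Phi(u)u^{-2}du<\infty$. So $\sigma=0$ and $\int_0^1\overline\Pi(y)\,dy<\infty$. Thus $X$ has bounded variation, and its drift is $A(0+)=b\ne0$. ∎
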